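\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}{Corollary}
\renewcommand{\thecorollaryletter}{\Alph{corollaryletter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{settingS}{Setting (S)}
\newtheorem*{settingT}{Setting (T)}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\SU}{SU}
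\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lyapunov exponents on compact character varieties]
{Lyapunov exponents of the modular group on compact character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D25, 37A35, 57K20, 53D30, 32G20}
\keywords{Lyapunov exponent, character variety, trace map, Teichm\"uller flow, Schwarz lemma, rotation number}

\begin{abstract}
The mapping class group of a surface acts by nonlinear symplectic maps on its compact character varieties, and Forni and Goldman suspended this action over the Teichm\"uller flow. We compute the Lyapunov exponent of their flow, for the symplectic measure, on every smooth two-dimensional $\SU(2)$-character variety of the once-punctured torus and of the four-punctured sphere. On the compact component of the cubic $x^2+y^2+z^2-xyz-2=2\cos\pi\theta$, it equals $1-\theta$. We also compute the sum of the exponents for a family of $\SU(n)$-character varieties, for every $n$. This gives the entropy of these flows and the exact growth rate of trace maps along almost every continued fraction. The proof uses the Schwarz lemma to reduce the problem to the monodromy along short loops around the cusps.
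\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be an oriented surface of finite type and let $G$ be a compact connected Lie group. Fix a conjugacy class of $G$ at each puncture. The representations $\pi_1(\Sigma)\to G$ with these peripheral classes, taken up to conjugation, form the relative character variety $M$. It carries a symplectic form, and hence a probability measure $\mu$, invariant under the pure mapping class group $\Mod(\Sigma)$. Goldman \cite{Go97} proved that the action is ergodic for $G=\SU(2)$. To study it by means of a single flow, Forni and Goldman \cite{FG} lifted the Teichm\"uller geodesic flow to the flat bundle with fiber $M$ over moduli space, and they deduced mixing of the lift from ergodicity of the action. The next invariants to understand are the rates of expansion.

\begin{problem}\label{pb:main}
Determine the Lyapunov exponents of the Forni--Goldman flow along the fibers, with respect to the symplectic measure.
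\end{problem}

For $G=\mathrm U(1)$ the action is linear, and one recovers the Kontsevich--Zorich exponents, whose sum is known \cite{KZ,Fo,EKZ}. For $G=\SU(2)$ the action is nonlinear already on the punctured torus, where a pseudo-Anosov class can have elliptic islands \cite{Br,FGLM1}. In this case Chung \cite{Ch} verified by computer a uniform expansion property for a random walk on a particular character variety. Cantat, Dupont and Martin-Baillon \cite{CDM} classified stationary measures for the four-punctured sphere. Recently, Forni, Goldman, Lawton and Matheus \cite{FGLM2} obtained nonzero fiber exponents for a measure carried by a finite cover of a Teichm\"uller curve, where the derivative reduces to a Kontsevich--Zorich cocycle. We know of no nonabelian case of Problem~\ref{pb:main} in the literature in which the value of an exponent was found.

In this paper we solve Problem~\ref{pb:main} for all the smooth two-dimensional $\SU(2)$-character varieties of the punctured torus and of the four-punctured sphere. We also find the sum of the exponents for a family of character varieties of arbitrary dimension (Theorem~\ref{t:A}). Both results come from a formula for Hamiltonian actions of Fuchsian groups (Theorem~\ref{t:B}).

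\subsection{Lyapunov exponents on character varieties}

We work in the following two situations. In each of them $M$ is a closed manifold, whose dimension we denote by $2N$.

\begin{settingS}
The surface $\Sigma$ is the four-punctured sphere, $G=\SU(2)$, and the $j$-th peripheral class has eigenvalues $e^{\pm i\pi\theta_j}$ with $0<\theta_j<1$. We put
\[
\ell=1-\max\bigl(|\theta_1-\theta_2|,|\theta_3-\theta_4|\bigr)-\max\bigl(|1-\theta_1-\theta_2|,|1-\theta_3-\theta_4|\bigr).
\]
We assume that $\ell>0$ and that $M$ contains no reducible representation. Then $N=1$.
\end{settingS}

\begin{settingT}
The surface $\Sigma$ is the once-punctured torus, $G=\SU(n)$ with $n\ge2$, and the peripheral class has the eigenvalue $e^{2\pi i\theta/n}$ with multiplicity $n-1$, where $0<\theta<1$. We put $\ell=1-\theta$. Then $N=n-1$. For $n=2$ this covers all noncentral classes.
\end{settingT}

In both cases the Teichm\"uller space is the upper half-plane $\HH$. We give it the metric of curvature $-1$ and the base point $o=i$. The group $\Mod(\Sigma)$ is $\Gamma(2)/\{\pm1\}$ in Setting (S) and $\SL_2(\Z)$ in Setting (T). The Forni--Goldman flow lives on
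\[
\Mod(\Sigma)\backslash(T^1\HH\times M)
\]
and is induced by the geodesic flow of speed $2$ on the first factor. It preserves the product of the Liouville measure and $\mu$.

Its exponents along the fibers are $\pm\lambda_1,\dots,\pm\lambda_N$, where $\lambda_1\ge\dots\ge\lambda_N\ge0$ are invariant measurable functions on $M$. They have the following description (cf.\ Section~\ref{s:exponents}). For almost every $(\xi,p)\in\partial\HH\times M$, and for every sequence $\gamma_k\in\Mod(\Sigma)$ such that $\gamma_ko$ tends to $\xi$ at bounded distance from a geodesic ray,
\begin{equation}\label{e:def}
\lambda_j(p)=\lim_{k\to\infty}\frac{\log\bigl(\text{$j$-th singular value of }D\gamma_k^{-1}(p)\bigr)}{\log\|\gamma_k\|}.
\end{equation}
Here $\|\gamma_k\|$ is the norm of a $2\times2$ matrix, so that the linear action of $\SL_2(\Z)$ on the torus has exponent $1$.

\begin{theoremletter}\label{t:A}
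In Setting \emph{(S)} and in Setting \emph{(T)} we have
\[
\int_M(\lambda_1+\dots+\lambda_N)\,d\mu=N\ell .
\]
If $G=\SU(2)$, then $\lambda_1=\ell$ almost everywhere.
\end{theoremletter}

\subsection{Application to trace maps}

For $n=2$ in Setting (T), a representation is a pair $(A,B)$. The coordinates $(x,y,z)=(\tr A,\tr B,\tr AB)$ identify $M$ with the sphere
\[
M_\theta=\{(x,y,z)\in[-2,2]^3\colon x^2+y^2+z^2-xyz-2=2\cos\pi\theta\}.
\]
It is preserved by $\mathsf S(x,y,z)=(y,x,z)$ and $\mathsf T(x,y,z)=(z,y,yz-x)$. The trace map $\Phi_a=\mathsf S\circ\mathsf T^a$ is induced by the substitution $(A,B)\mapsto(B,AB^a)$.

\begin{corollary}\label{c:trace}
Let $0<\theta<1$. For almost every $\alpha=[0;a_1,a_2,\dots]$ and almost every $p\in M_\theta$,
\[
\lim_{k\to\infty}\frac1k\log\bigl\|D(\Phi_{a_k}\circ\dots\circ\Phi_{a_1})(p)\bigr\|=(1-\theta)\,\frac{\pi^2}{12\log2}.
\]
\end{corollary}

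\begin{proof}
Regard $\tau\in\HH$ as the torus $\C/(\Z+\tau\Z)$ with holonomies $A$ and $B$ along $1$ and $\tau$. Let $P_k/Q_k$ be the convergents of $\alpha$. The composition $\Phi_{a_k}\circ\dots\circ\Phi_{a_1}$ is the change of marking to the basis $(P_{k-1}+Q_{k-1}\tau,\;P_k+Q_k\tau)$. If $k$ is odd we follow it by $\mathsf S$, to preserve the orientation. We obtain a mapping class $\gamma_k^{-1}$, and $\|\gamma_k\|$ is comparable to $Q_k$. The new basis is a square basis at the point
\[
\gamma_ko=\frac{-P_kQ_k-P_{k-1}Q_{k-1}+i}{Q_k^2+Q_{k-1}^2}.
\]
Since $Q_j|Q_j\alpha-P_j|\le1$, we have $|\mathrm{Re}\,\gamma_ko+\alpha|\le2\,\mathrm{Im}\,\gamma_ko$. Thus $\gamma_ko$ tends to $-\alpha$ at bounded distance from a vertical line. We conclude by \eqref{e:def}, Theorem~\ref{t:A} and L\'evy's theorem that $k^{-1}\log Q_k\to\pi^2/(12\log2)$ for almost every $\alpha$.
\end{proof}

\subsection{Exponents and twists at the cusps}

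Let $(M,\omega)$ be symplectomorphic to $\CP^N$ with the Fubini--Study form, scaled so that $[\omega]=c_1(M)$. Let $\mu$ be its normalized volume. Let $\Gamma\subset\PSL_2(\R)$ be a torsion-free lattice which acts on $M$ by Hamiltonian diffeomorphisms, and let $Y=\Gamma\backslash\HH$.

\begin{definition}\label{d:hodge}
A \emph{Hodge family} is a continuous family of complex Lagrangian subspaces $E_{\tau,p}\subset T_pM\otimes\C$, for $(\tau,p)\in\HH\times M$, such that:
\begin{enumerate}[\rm (a)]
\item the Hermitian form $i\omega(v,\bar w)$ is positive definite on $E_{\tau,p}$;
\item for each $p$, the map $\tau\mapsto E_{\tau,p}$ is holomorphic;
\item $D\gamma(E_{\tau,p})=E_{\gamma\tau,\gamma p}$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{definition}

Consider an effective Hamiltonian action of $\R^N/\Z^N$ on $M$, with moment map $m\colon M\to\R^N$ of mean zero. Our sign convention is $\omega=\sum dm_j\wedge d\varphi_j$ in action-angle coordinates. For a smooth function $H$ on $\R^N$, the time-one map of $H\circ m$ is $(m,\varphi)\mapsto(m,\varphi+\nabla H(m))$. We call it the \emph{toric twist} with data $(m,H)$.

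At each cusp of $Y$ we choose a parabolic generator which is conjugate in $\PSL_2(\R)$ to $\tau\mapsto\tau+1$. Denote these generators by $T_1,\dots,T_b$.

\begin{theoremletter}\label{t:B}
Suppose that the action admits a Hodge family and that each $T_\nu$ acts as a toric twist, with data $(m_\nu,H_\nu)$. Then the limits \eqref{e:def} exist almost everywhere for sequences in $\Gamma$, and
\[
\int_M(\lambda_1+\dots+\lambda_N)\,d\mu=\frac{2}{|\chi(Y)|}\sum_{\nu=1}^b\int_M\langle m_\nu,\nabla H_\nu(m_\nu)\rangle\,d\mu .
\]
\end{theoremletter}

The torus action may change from one cusp to another. The formula does not involve the relative position of these actions.

Let us outline the proof. By the formula of Kontsevich and Forni \cite{KZ,Fo}, the left-hand side is an average of the curvature of $\det E$. We integrate this curvature over $M$ first. The resulting form on $\HH$ has a primitive, which the Schwarz lemma bounds in the hyperbolic metric. The primitive is not invariant, and its defect under $\gamma$ is the differential of the mean angle through which $\gamma$ turns $\det E$. Loops around the cusps can be taken arbitrarily short, so in Stokes' formula only the angles of the $T_\nu$ survive. These can be computed because the $T_\nu$ are integrable.

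The mean angle is not a new object. It goes back to Ruelle \cite{Ru}, Barge--Ghys \cite{BG} and Gambaudo--Ghys \cite{GG}, and the version that we use is due to Py \cite{Py}. Shelukhin \cite{Sh} related it to the K\"ahler form on the space of compatible almost complex structures. For linear representations, the expression of a Toledo invariant through boundary rotation numbers is due to Burger--Iozzi--Wienhard \cite{BIW}. Our contribution is to combine these ideas with a Hodge family, so as to obtain Lyapunov exponents of a nonlinear action, and to evaluate the result.

For $n\ge3$ the method gives only the sum of the exponents.

\begin{question}
In Setting (T), what are the individual exponents $\lambda_j$ as functions of $\theta$?
\end{question}

\section{Further applications and remarks}

\subsection{Application to entropy}

Pesin's formula turns Theorem~\ref{t:A} into an isomorphism invariant (cf.\ Section~\ref{s:entropy}).

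\begin{corollaryletter}\label{c:entropy}
In Settings \emph{(S)} and \emph{(T)}, the Forni--Goldman flow has metric entropy $2+N\ell$. In particular, the measure-preserving actions of $\SL_2(\Z)$ on the spheres $M_\theta$, $0<\theta<1$, are pairwise non-isomorphic.
\end{corollaryletter}

\subsection{The extreme values of the parameter}

At $\theta=0$ the surface $M_\theta$ becomes the quotient of a torus by $\pm1$, with the linear action of $\SL_2(\Z)$ and exponent $1$. At $\theta=1$ it shrinks to the quaternion representation. Theorem~\ref{t:A} says that the exponent is an affine function of $\theta$ in between. The proof will show that, for $G=\SU(2)$, the number $\ell$ is proportional to the area of $M$ for Goldman's form.

\subsection{Other remarks}

If $Y$ is compact, Theorem~\ref{t:B} gives zero exponents. By \eqref{e:k} and \eqref{e:kontsevich} below, the Hodge family is then independent of $\tau$, and $\Gamma$ preserves a continuous Riemannian metric on $M$. In this sense all the expansion comes from the cusps.

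We do not treat surfaces of higher complexity, nor the exceptional parameters for which the character variety of the four-punctured sphere contains reducible points.

\section{Preliminaries for Theorem~\ref{t:B}}

\subsection{Positive Lagrangians}

Let $(V,\omega)$ be a real symplectic space of dimension $2N$, and put $h(v,w)=i\omega(v,\bar w)$ on $V\otimes\C$. A complex Lagrangian subspace $E$ is \emph{positive} if $h$ is positive definite on it. Then $V\otimes\C=E\oplus\bar E$ is an $h$-orthogonal sum, and we define a norm by
\[
\|v+\bar w\|_E^2=h(v,v)+h(w,w),\qquad v,w\in E .
\]

Fix a positive Lagrangian $E_0$. The positive Lagrangians $E$ are the graphs of the maps $Z\colon E_0\to\bar E_0$ which are symmetric with respect to $\omega$ and satisfy $\|Z\|<1$. Write the singular values of $Z$ as $\tanh t_j$, where $t_j=t_j(E_0,E)$ and $t_1\ge\dots\ge t_N\ge0$. Diagonalizing $Z$ in a unitary basis, one sees that the identity map from $(V,\|\cdot\|_{E_0})$ to $(V,\|\cdot\|_E)$ has singular values $e^{\pm t_j}$. We put
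\[
u(E_0,E)=\sum_j\log\cosh t_j=-\tfrac12\log\det(1-Z^*Z).
\]

The map $v\mapsto v+Zv$ induces a map $\det E_0\to\det E$ of norm $e^{-u(E_0,E)}$. Dividing by this norm, we get an isometry
\[
\pi_{E,E_0}\colon\det E_0\to\det E .
\]
Extend $h$ to $\bigwedge^N(V\otimes\C)$. Then $\pi_{E,E_0}$ is the only isometry such that $h(\pi_{E,E_0}e,e)>0$ for $e\ne0$. In particular it commutes with symplectic maps.

\begin{lemma}\label{l:triangle}
There is a continuous real function $c$ of three positive Lagrangians such that $|c|\le N/4$, $c(E_0,E_0,E)=0$, and
\[
\pi_{E_2,E_1}\pi_{E_1,E_0}=e^{2\pi i\,c(E_0,E_1,E_2)}\,\pi_{E_2,E_0}.
\]
\end{lemma}

\begin{proof}
Let $E_1,E_2$ be the graphs of $Z_1,Z_2$, and let $e_j=\pi_{E_j,E_0}e$ for a unit vector $e$. Then $h(e_1,e_2)$ is a positive multiple of $\det(1-Z_2^*Z_1)$, and $\pi_{E_2,E_1}e_1$ is $e_2$ multiplied by the phase of this number. The eigenvalues of $1-Z_2^*Z_1$ have positive real parts. Take for $2\pi c$ the sum of their principal arguments.
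\end{proof}

\subsection{The Schwarz lemma}

We write $\Delta$ and $dA$ for the hyperbolic Laplacian and area form, so that $d{*}du=\Delta u\,dA$.

\begin{lemma}\label{l:schwarz}
Let $\tau\mapsto E_\tau$ be a holomorphic family of positive Lagrangians in $V\otimes\C$. Let $\tau_0\in\HH$ and put $u(\tau)=u(E_{\tau_0},E_\tau)$. Then:
\begin{enumerate}[\rm (i)]
\item the functions $t_j(E_\tau,E_{\tau'})$ are $\frac12$-Lipschitz in each variable, and $|du|\le N/2$;
\item the function $K=\Delta u$ does not depend on $\tau_0$, and $0\le K\le N/2$;
\item for a unit vector $e\in\det E_{\tau_0}$, the section $\sigma(\tau)=\pi_{E_\tau,E_{\tau_0}}e$ satisfies $\nabla\sigma=-i({*}du)\,\sigma$, where $\nabla$ is the Chern connection of $\det E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a disc coordinate $w$ centered at $\tau_0$, and write $E_\tau$ as the graph of $Z(w)$. The Schwarz lemma gives $\|Z(w)\|\le|w|$, that is, $t_1(E_{\tau_0},E_\tau)\le\frac12\dist(\tau_0,\tau)$. As $\tau_0$ is arbitrary, the norms attached to $E_\tau$ and $E_{\tau'}$ differ by a factor at most $e^{\dist(\tau,\tau')/2}$. The min-max principle for singular values now gives (i).

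The section $s=e^{-u}\sigma$ is holomorphic and has norm $e^{-u}$. Hence $\nabla s=-2\partial u\cdot s$, and $\nabla\sigma=(\bar\partial u-\partial u)\sigma$, which is (iii). Another choice of $\tau_0$ multiplies $s$ by a holomorphic function without zeros, so it does not change $\Delta u$. Finally, expanding $u$ at $w=0$, we find
\begin{equation}\label{e:k}
K(\tau_0)=\tfrac12\tr\bigl(Z'(0)^*Z'(0)\bigr).
\end{equation}
Since $\|Z'(0)\|\le1$, this proves (ii).
\end{proof}

\subsection{The exponents}\label{s:exponents}

Suppose that a Hodge family is given. Let $X=\Gamma\backslash(T^1\HH\times M)$, with its invariant probability measure. For $v\in T^1\HH$, let $v_R$ be the point at distance $R$ along the geodesic ray defined by $v$. The norms attached to $E_{\tau,p}$ descend to the vertical tangent bundle of $X$. By Lemma~\ref{l:schwarz}(i), the derivative cocycle is bounded in bounded time. Oseledets' theorem shows that the limits
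\begin{equation}\label{e:oseledets}
\lambda_j=\lim_{R\to\infty}\frac2R\,t_j(E_{v_0,p},E_{v_R,p})
\end{equation}
exist almost everywhere. By the same lemma, their existence and their values depend only on $p$ and on the endpoint $\xi$ of the ray.

In a unitary representation of $\PSL_2(\R)$, a vector fixed by the diagonal subgroup is fixed by the whole group \cite{Mo}. Applied to $L^2(X)$, this shows that each $\lambda_j$ agrees almost everywhere with a $\Gamma$-invariant function of $p$.

Give $M$ the continuous Riemannian metric attached to $E_o$. By equivariance, the singular values of $D\gamma^{-1}(p)$ are $\exp(\pm t_j(E_{o,p},E_{\gamma o,p}))$. Moreover $\log\|\gamma\|=\frac12\dist(o,\gamma o)$. Therefore \eqref{e:def} follows from \eqref{e:oseledets} and Lemma~\ref{l:schwarz}(i). Note also that \eqref{e:oseledets} is unchanged when $\Gamma$ is replaced by a subgroup of finite index.

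\section{The mean angle of a toric twist}

We recall Py's construction \cite{Py} in the form that we need. Let $(M,\omega)$ be as in Theorem~\ref{t:B}, and let $L$ be a Hermitian line bundle with a connection whose Chern form is $\omega$. A Hamiltonian isotopy has a unique Hamiltonian $F_t$ of mean zero. It lifts to $L$ by parallel transport along the orbits, multiplied by $\exp(-2\pi i\int F_t\,dt)$. These are the usual prequantum lifts, and they are compatible with composition.

Let $\mathcal E$ be the space of continuous positive Lagrangian subbundles of $TM\otimes\C$. Each $E\in\mathcal E$ is the bundle $T^{0,1}M$ of a compatible almost complex structure. Thus $c_1(E)=-[\omega]$, and $\det E\otimes L$ is trivial. Fix $E_0\in\mathcal E$ and a continuous unit section $\sigma_0$ of $\det E_0\otimes L$. For $E\in\mathcal E$, put $\sigma_E=\pi_{E,E_0}\sigma_0$.

Let $f=(f_t)_{0\le t\le1}$ be a Hamiltonian isotopy starting at the identity. There is a unique continuous function $r_t(p)$, with $r_0=0$, such that
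\begin{equation}\label{e:angle}
f_{t*}\bigl(\sigma_E(p)\bigr)=e^{2\pi i\,r_t(p)}\,\sigma_{f_{t*}E}(f_tp).
\end{equation}
We write $r(f,E)=r_1$. The definition and Lemma~\ref{l:triangle} give
\begin{align}
r(fg,E)&=r(f,g_*E)\circ g+r(g,E),\label{e:cocycle}\\
r(f,E)&=r(f,E_0)+c(E_0,f_*E_0,f_*E)\circ f.\label{e:change}
\end{align}

Suppose that $f$ is a loop. Its lift ends at the multiplication by a constant on $L$, so by continuity $r(f,E)$ is a constant independent of $E$. To identify it, span an orbit of $f$ by a disc and trivialize $TM$ and $L$ over the disc. The factor $\det E$ contributes the Maslov index of the linearized loop, and the factor $L$ contributes the action of the orbit. Thus, up to sign, $r(f,E)$ is the mixed action--Maslov invariant of Polterovich \cite{Po}. We use the following known result.

\begin{theorem}\label{t:maslov}
The mixed action--Maslov homomorphism $\pi_1(\Ham(\CP^N))\to\R$ is zero.
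\end{theorem}

\begin{proof}
For $N=1$ the fundamental group has order two, by Smale's theorem \cite{Sm} and Moser's argument. For general $N$, see \cite{EP,McD} and the account in \cite{Bra}.
\end{proof}

Consequently, the lift to $L$ and the function $r(f,E)$ depend only on the diffeomorphism $f_1$. From now on we regard \eqref{e:cocycle} and \eqref{e:change} as identities for Hamiltonian diffeomorphisms.

\begin{proposition}\label{p:twist}
Let $T$ be a toric twist with data $(m,H)$. Then for every $E\in\mathcal E$,
\[
\lim_{k\to\infty}\frac1k\int_M r(T^k,E)\,d\mu=\int_M\langle m,\nabla H(m)\rangle\,d\mu .
\]
\end{proposition}

\begin{proof}
By \eqref{e:change} we may take $E=E_0$. Adding a constant to $H$, we may assume that $H\circ m$ has mean zero. Denote the torus action by $\zeta\mapsto a_\zeta$. Fix $p\in M$, and put $x=m(p)$ and $\zeta=\nabla H(x)$. The function $H\circ m-\langle m,\zeta\rangle$ has mean zero, and its flow is
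\[
g_t(q)=a_{t(\nabla H(m(q))-\zeta)}\,q .
\]
Hence $T^k=a_{k\zeta}\circ g_k$. The flow $g_t$ fixes $p$, and $Dg_t(p)$ is an affine function of $t$. By \eqref{e:cocycle},
\[
r(T^k,E_0)(p)=r(a_{k\zeta},g_{k*}E_0)(p)+r(g_k,E_0)(p).
\]
The first term is bounded independently of $p$ and $k$, by \eqref{e:change} and the compactness of the torus and of $M$.

In the second term, the factor $L_p$ contributes $k(\langle x,\zeta\rangle-H(x))$. The factor $\det E_0$ contributes the variation on $[0,k]$ of
\[
\frac1{2\pi}\arg h\bigl(Dg_t(p)\,e,\,e\bigr),
\]
where $e$ is a unit vector of $\det E_{0,p}$. The function $h(Dg_t(p)e,e)$ is a polynomial in $t$ of degree at most $N$ with no real zero. Its argument therefore varies by at most $N\pi$. We conclude that, uniformly in $p$,
\[
r(T^k,E_0)(p)=k\bigl(\langle m(p),\nabla H(m(p))\rangle-H(m(p))\bigr)+O(1).
\]
Integration over $M$ finishes the proof.
\end{proof}

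\section{Proof of Theorem~\ref{t:B}}

\begin{proof}[Proof of Theorem~\ref{t:B}]
The existence of the exponents was shown in Section~\ref{s:exponents}. Let $\Lambda$ be the integral of their sum. Let $K(\tau,p)$ be the function of Lemma~\ref{l:schwarz}(ii) for the family $\tau\mapsto E_{\tau,p}$. It is bounded and $\Gamma$-invariant. Thus $\bar K(\tau)=\int_MK(\tau,p)\,d\mu(p)$ is a bounded function on $Y$.

We first express $\Lambda$ through $\bar K$, following \cite{KZ,Fo}. Let $U(R)$ be the integral of $u(E_{v_0,p},E_{v_R,p})$ over $X$, and let $\kappa$ be the mean of $\bar K$ on $Y$. For fixed $(v_0,p)$, Green's formula gives
\[
\text{mean of }u(E_{v_0,p},E_{v_R,p})=\int_0^R\frac{ds}{\sinh s}\int_0^s\bigl(\text{mean of }K(v_t,p)\bigr)\sinh t\,dt,
\]
where the means are taken over the directions at $v_0$. The geodesic flow preserves the measure of $X$, so the integral of $K(v_t,p)$ over $X$ equals $\kappa$ for every $t$. Hence $U(R)=2\kappa\log\cosh(R/2)$. By \eqref{e:oseledets} and bounded convergence, $2U(R)/R$ tends to $\Lambda$. Since $Y$ has area $2\pi|\chi(Y)|$, we obtain
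\begin{equation}\label{e:kontsevich}
\Lambda=2\kappa=\frac{2}{|\chi(Y)|}\cdot\frac1{2\pi}\int_Y\bar K\,dA .
\end{equation}

Next we construct a primitive. Put $u_p(\tau)=u(E_{o,p},E_{\tau,p})$ and
\[
\eta=\frac1{2\pi}\int_M{*}du_p\;d\mu(p).
\]
By Cauchy's estimates, all derivatives of $u_p$ in $\tau$ are continuous in $(\tau,p)$. So $\eta$ is a smooth $1$-form on $\HH$, and Lemma~\ref{l:schwarz} gives
\begin{equation}\label{e:eta}
d\eta=\frac1{2\pi}\bar K\,dA,\qquad|\eta|\le\frac N{4\pi}.
\end{equation}

Write $E_\tau\in\mathcal E$ for the bundle $p\mapsto E_{\tau,p}$, and use $E_0=E_o$ to define $r$. For $\gamma\in\Gamma$ put
\[
\bar r_\gamma(\tau)=\int_Mr(\gamma,E_\tau)\,d\mu .
\]
The element $\gamma$ maps the line bundle $\det E\otimes L$ over $\HH\times\{p\}$ holomorphically and isometrically to the one over $\HH\times\{\gamma p\}$. It therefore preserves the Chern connections. We differentiate \eqref{e:angle} in $\tau$ and apply Lemma~\ref{l:schwarz}(iii), which gives
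\[
\gamma^*({*}du_{\gamma p})-{*}du_p=2\pi\,d_\tau\bigl(r(\gamma,E_\tau)(p)\bigr).
\]
Integrate this identity and \eqref{e:cocycle} against the invariant measure $\mu$. We get
\[
\gamma^*\eta-\eta=d\bar r_\gamma,\qquad\bar r_{\gamma\delta}=\bar r_\gamma\circ\delta+\bar r_\delta .
\]
Choose a smooth function $\psi$ on $\HH$ whose translates under $\Gamma$ form a locally finite partition of unity, and put $F=-\sum_\gamma(\psi\circ\gamma)\,\bar r_\gamma$. The second identity shows that $F\circ\delta-F=\bar r_\delta$ for all $\delta\in\Gamma$. By the first, $\beta=\eta-dF$ is $\Gamma$-invariant. It thus defines a form on $Y$, with $d\beta=\frac1{2\pi}\bar K\,dA$.

It remains to apply Stokes' theorem. For each $\nu$, choose a coordinate on $\HH$ in which $T_\nu\tau=\tau+1$, and remove from $Y$ the cusp neighborhood $\{\mathrm{Im}\,\tau>y\}$, with $y$ large. The corresponding boundary loop runs from $iy+1$ to $iy$ and has hyperbolic length $1/y$. For every $k\ge1$, the integral of $\beta$ along it equals
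\[
-\frac1k\int_{iy}^{iy+k}\beta=\frac1k\,\bar r_{T_\nu^k}(iy)-\frac1k\int_{iy}^{iy+k}\eta .
\]
By \eqref{e:eta}, the last term is at most $N/(4\pi y)$ in absolute value. We let $k\to\infty$, using Proposition~\ref{p:twist}, and then let $y\to\infty$. This yields
\[
\frac1{2\pi}\int_Y\bar K\,dA=\sum_{\nu=1}^b\int_M\langle m_\nu,\nabla H_\nu(m_\nu)\rangle\,d\mu .
\]
Together with \eqref{e:kontsevich}, this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{t:A}}

In Setting (T), as in Setting (S), every representation in $M$ is irreducible. Indeed, a reducible one would have a summand of some rank $0<k<n$ on which the commutator of the generators is the scalar $e^{2\pi i\theta/n}$. This is impossible, since a commutator has determinant one.

Thus $M$ is a closed manifold in both settings. Its tangent space at $\rho$ is
\[
T_\rho M=\mathrm{im}\bigl(H^1_c(\Sigma,\mathfrak g_\rho)\to H^1(\Sigma,\mathfrak g_\rho)\bigr),
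\]
where $\mathfrak g_\rho$ is the adjoint local system. Goldman's symplectic form is $\omega_G(\alpha,\beta)=\int_\Sigma\langle\alpha\wedge\beta\rangle$, for an invariant inner product on $\mathfrak g$ \cite{GHJW}.

\subsection{The Hodge family}

The next lemma is standard Hodge theory. We include the proof of holomorphy.

\begin{lemma}\label{l:hodge}
The action of $\Mod(\Sigma)$ on $(M,\omega_G)$ admits a Hodge family.
\end{lemma}

\begin{proof}
View $\Sigma$ as a flat torus, or as its quotient by $\pm1$, with the marked points removed. If $z$ is the flat coordinate at $o$, then the complex structure $\tau$ has the coordinate $z+w\bar z$, where $w=(i-\tau)/(i+\tau)$. The space of square-integrable $1$-forms is the same for all $\tau$.

By \cite{Zu}, the space $T_\rho M\otimes\C$ is the space of closed $L^2$ forms with values in $\mathfrak g_\rho\otimes\C$, modulo the closure of $dC_c^\infty$. Each class has a unique harmonic representative, which is the sum of a holomorphic and an antiholomorphic form. Let $E_{\tau,\rho}$ be the space of classes of holomorphic forms. It is a positive Lagrangian, and the construction is equivariant. For fixed $\tau$, it is the bundle $T^{0,1}M$ for the complex structure of $M$ as a moduli space of stable parabolic bundles \cite{MS}. In particular it is continuous in $\rho$.

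Now fix $\rho$, and take types with respect to $o$. For $f\in C_c^\infty$, Stokes' theorem gives $\|\partial f\|=\|\bar\partial f\|$. Let $S$ be the operator from $L^2$ forms of type $(0,1)$ to $L^2$ forms of type $(1,0)$ which sends $\bar\partial f$ to $\partial f$ and vanishes on the orthogonal complement of these forms. That complement consists of the antiholomorphic forms. Hence $\|S\|\le1$, and $\vartheta+S\vartheta$ is closed for every $\vartheta$. Let $J$ be the isometry $f\,dz\mapsto f\,d\bar z$. For a holomorphic $L^2$ form $\alpha$ and $|w|<1$, put $\alpha_w=(1-wSJ)^{-1}\alpha$. Then
\[
\alpha_w+wJ\alpha_w=\alpha+(1+S)(wJ\alpha_w)
\]
is closed, has type $(1,0)$ for $\tau$, and depends holomorphically on $w$. The component of its class in $E_{o,\rho}$ is $[\alpha]$. So these classes fill $E_{\tau,\rho}$, which is therefore holomorphic in $\tau$. Joint continuity follows from the uniform Lipschitz bound in Lemma~\ref{l:schwarz}(i).
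\end{proof}

\subsection{Dehn twists}

We use two standard facts on toric manifolds. The moment map pushes $\mu$ to the uniform measure on the moment polytope. If the polytope is a multiple of a unimodular simplex, then $M$ is $\CP^N$ with a multiple of the Fubini--Study form \cite{De}, and $[\omega]=c_1(M)$ exactly when the edges have lattice length $N+1$.

\begin{lemma}\label{l:dehn}
A positive multiple $\omega$ of $\omega_G$ makes $M$ symplectomorphic to $\CP^N$ with $[\omega]=c_1(M)$. For one of the two choices of handedness, the Dehn twist about every essential nonperipheral simple closed curve is a toric twist, and its data satisfy
\[
\int_M\langle m,\nabla H(m)\rangle\,d\mu=
\begin{cases}
\ell/6&\text{in Setting \emph{(S)}},\\
N\ell/12&\text{in Setting \emph{(T)}}.
\end{cases}
\]
\end{lemma}

\begin{proof}
In Setting (S), choose peripheral generators with $c_1c_2c_3c_4=1$ such that the curve is $c_1c_2$. Let $e^{\pm i\pi s}$, with $0\le s\le1$, be the eigenvalues of $\rho(c_1c_2)$. An $\SU(2)$-representation of a pair of pants is determined by its boundary angles, and it exists exactly when they satisfy the spherical triangle inequalities. Hence $s$ ranges over the interval with endpoints
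\[
s_-=\max(|\theta_1-\theta_2|,|\theta_3-\theta_4|),\qquad s_+=1-\max(|1-\theta_1-\theta_2|,|1-\theta_3-\theta_4|).
\]
If $s_-=0$ or $s_+=1$, then $M$ contains a diagonal representation. So $0<s<1$ on $M$, and $s$ is smooth.

By Goldman's formula \cite{Go86,Go97} (see also \cite{JW}), a universal multiple of $s$ generates the following circle action: the element $\zeta\in\R/\Z$ conjugates $\rho(c_1)$ and $\rho(c_2)$ by the matrix with eigenvalues $e^{\pm i\pi\zeta}$ on the eigenlines of $\rho(c_1c_2)$. The level sets of $s$ are the orbits, and the orbits are free for $s_-<s<s_+$. Thus the area of $M$ is a universal multiple of $s_+-s_-$. It follows that $s_+-s_-=\ell$ for all three partitions of the punctures into pairs, and that $M$ is a sphere.

After rescaling, the moment map is $m=\frac2\ell(s-s_0)$, where $s_0$ is the midpoint of the interval. The Dehn twist acts on each orbit by $\zeta=s$. The sign in Goldman's formula is the same for all curves, and it determines the handedness for which $\nabla H(m)=s$. For this handedness,
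\[
\int_M\langle m,\nabla H(m)\rangle\,d\mu=\frac2\ell\int_M(s-s_0)^2\,d\mu=\frac2\ell\cdot\frac{\ell^2}{12}=\frac\ell6 .
\]

In Setting (T), let $A$ and $B$ be the holonomies of the curve and of a dual curve. Write the eigenvalues of $A$ as $e^{2\pi ia_j}$, where $a$ belongs to the alcove
\[
\mathfrak A=\Bigl\{a\in\R^n\colon\sum a_j=0,\ a_1\ge\dots\ge a_n\ge a_{n+1}\Bigr\},\qquad a_{n+1}:=a_1-1 .
\]
Feh\'er and Klim\v c\'ik \cite{FK} proved the following. The manifold $M$ is connected, and the image of $a$ is the simplex
\[
\{a\in\mathfrak A\colon a_j-a_{j+1}\ge\theta/n\text{ for }1\le j\le n\}=a_*+\ell(\mathfrak A-a_*),
\]
where $a_*$ is the barycenter of $\mathfrak A$. Moreover, a constant multiple of $a$ is the moment map, for the Euclidean pairing, of an effective action of the diagonal torus of $\SU(n)$. In an eigenbasis of $A$, this action is $(A,B)\mapsto(A,Be^{2\pi i\zeta})$.

The simplex has edges of lattice length $\ell$. After rescaling we thus have $m=\frac n\ell(a-a_*)$. The Dehn twist $(A,B)\mapsto(A,BA)$ acts by $\zeta=a$, so $\nabla H(m)=a$ for the appropriate handedness.

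The second moment of a simplex with $n$ vertices $v_j$ about its barycenter is $\sum|v_j-a_*|^2/(n(n+1))$. The vertices of $\mathfrak A$ are permuted transitively by its isometries, and one of them is $0$. Since $(a_*)_j=(n+1-2j)/(2n)$, all of them are at squared distance $(n^2-1)/(12n)$ from $a_*$. So the second moment of $\mathfrak A$ is $(n-1)/(12n)$, and
\[
\int_M\langle m,\nabla H(m)\rangle\,d\mu=\frac n\ell\int_M|a-a_*|^2\,d\mu=\frac n\ell\cdot\ell^2\cdot\frac{n-1}{12n}=\frac{N\ell}{12}.\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
The group $\Mod(\Sigma)$ is generated by Dehn twists, so it acts by Hamiltonian diffeomorphisms by Lemma~\ref{l:dehn}. It has a Hodge family by Lemma~\ref{l:hodge}.

In Setting (S) take $\Gamma=\Mod(\Sigma)$. Then $Y$ is a sphere with three cusps, and the $T_\nu$ are Dehn twists. In Setting (T) take $\Gamma=\Gamma(3)$, which embeds in $\PSL_2(\R)$ as a torsion-free lattice. Then $Y$ is a sphere with four cusps, and the $T_\nu$ are cubes of Dehn twists. In each case all these twists have the same handedness, and taking a $k$-th power multiplies $H$ by $k$.

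By Theorem~\ref{t:B} and Lemma~\ref{l:dehn}, the integral of $\lambda_1+\dots+\lambda_N$ is respectively
\[
\pm\frac21\cdot3\cdot\frac\ell6=\pm\ell\qquad\text{and}\qquad\pm\frac22\cdot4\cdot3\cdot\frac{N\ell}{12}=\pm N\ell .
\]
The integral is nonnegative, so the sign is positive. Finally, for $G=\SU(2)$ the action is ergodic \cite{Go97}, and the invariant function $\lambda_1$ is almost everywhere constant.
\end{proof}

\section{Proof of Corollary~\ref{c:entropy}}\label{s:entropy}

\begin{proof}[Proof of Corollary~\ref{c:entropy}]
A finite extension has the same entropy, so we may use the group $\Gamma$ of the preceding proof. Choose an ideal fundamental polygon for $\Gamma$. It identifies the time-one map of the flow with a skew product
\[
(v,p)\mapsto(g(v),\gamma(v)p)
\]
on $T^1Y\times M$. Here $\gamma(v)\in\Gamma$, and $g$ is the time-one map of the geodesic flow of speed $2$, which has entropy $2$.

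Over a compact part of $Y$, the element $\gamma(v)$ takes finitely many values. If $v$ lies at height $y$ in the $\nu$-th cusp, then $\gamma(v)=\gamma'T_\nu^k\gamma''$, where $\gamma',\gamma''$ belong to a fixed finite set and $|k|=O(y)$. The $C^2$-norm of the $k$-th power of a toric twist is $O(1+k^2)$. Since $\log y$ is integrable in the cusps, the functions $\log^+\|\gamma(v)^{\pm1}\|_{C^2}$ are integrable.

Pesin's formula for random diffeomorphisms \cite{BL} applies to such volume-preserving skew products. It says that the entropy relative to the base is the integral of the sum of the positive fiber exponents. By Theorem~\ref{t:A} this is $N\ell$. The Abramov--Rokhlin formula then gives the total entropy $2+N\ell$.

An isomorphism between two measure-preserving actions of $\SL_2(\Z)$ induces an isomorphism between the associated flows. For $M_\theta$ the entropy of the flow is $3-\theta$, and the last assertion follows.
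\end{proof}

\end{document}
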